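\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathpazo}
\usepackage{algorithm,algorithmic}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\x}{{\boldsymbol x}}
\newcommand{\y}{{\boldsymbol y}}
\newcommand{\z}{{\boldsymbol z}}
\newcommand{\bu}{{\boldsymbol u}}
\newcommand{\ba}{{\boldsymbol a}}
\newcommand{\bb}{{\boldsymbol b}}
\newcommand{\e}{{\boldsymbol e}}
\newcommand{\q}{{\boldsymbol q}}
\newcommand{\SV}{\mathsf{SV}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\SPSU}{\Sigma^{[k]}\Pi\Sigma\wedge}
\newcommand{\SPSP}[2]{\Sigma^{[#1]}\Pi\Sigma\Pi^{[#2]}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\newtheorem{definition}[equation]{Definition}
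\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{One identity test for bounded top-fanin depth-4 circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Polynomial Identity Testing (PIT) for $\sum_{i=1}^k\prod_j g_{ij}$, where the $g_{ij}$ are either sums of univariates ($\SPSU$ circuits) or polynomials of degree at most $\delta$ ($\SPSP{k}{\delta}$ circuits). For circuits of size $s$, Dutta, Dwivedi and Saxena (CCC 2021) tested the first model in whitebox time $s^{O(k7^k)}$ and blackbox time $s^{O(k\log\log s)}$, and the second in blackbox time $s^{O(\delta^2k\log s)}$.

We give short proofs of all three bounds, in stronger form. The algorithm is always the same: evaluate the circuit on the Shpilka--Volkovich generator. It tests $\SPSU$ in \emph{blackbox} time $s^{O(k)}$ over every field, and $\SPSP{k}{\delta}$ in time $s^{O(\delta k\log s)}$ in zero or large characteristic. The main step is a one-page lemma, proved by moving a Newton polygon continuously. The same lemma yields \emph{polynomial}-time blackbox PIT for $\SPSP{k}{\delta}$, for all constants $k,\delta$ and over every field.
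\end{abstract}

\noindent\textbf{2012 ACM Subject Classification } Theory of computation $\to$ Algebraic complexity theory.

\tableofcontents

\section{Introduction: PIT at depth four}

An algebraic circuit builds a polynomial from variables and constants by additions and multiplications. Polynomial Identity Testing (PIT) asks whether that polynomial is zero. A \emph{whitebox} algorithm may read the circuit, while a \emph{blackbox} algorithm sees only its values. One random evaluation settles the question with high probability, and the challenge is to do without randomness. Depth four is already close to the general case \cite{AV08}, so much effort has gone into depth-$4$ circuits whose top gate has few inputs.

\emph{Two models.} We consider polynomials
\begin{equation}\label{eq:model}
 f\;=\;T_1+\dots+T_k,\qquad T_i\;=\;\prod_j g_{ij}\;\in\;\F[x_1,\dots,x_n].
\end{equation}
In a $\SPSU$ circuit each factor is a \emph{sum of univariates}, i.e.\ has the form $h_1(x_1)+\dots+h_n(x_n)$. In a $\SPSP{k}{\delta}$ circuit each factor has degree at most $\delta$. Throughout, $s$ is the size of the circuit and $d\le s$ bounds the degrees of the $T_i$.

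Dutta, Dwivedi and Saxena \cite{DDS21} gave three deterministic tests for these models, in zero or large characteristic. Their Theorem~1.1 tests $\SPSU$ in whitebox time $s^{O(k7^k)}$. Their Theorem~1.2 tests (a) $\SPSU$ in blackbox time $s^{O(k\log\log s)}$, and (b) $\SPSP{k}{\delta}$ in blackbox time $s^{O(\delta^2k\log s)}$. We reprove all three, without using any other PIT algorithm as a subroutine.

\subsection{Main results: One generator for three PITs}

Let $\SV_m:\F^{2m}\to\F^n$ be the generator of Shpilka and Volkovich \cite{SV15}, recalled in Section~\ref{sec:basics}. It \emph{hits} $f$ if $f\circ\SV_m$ is a nonzero polynomial. This can be checked with $s^{O(m)}$ evaluations of $f$, so the only issue is how large $m$ must be.

\begin{theorem}[$\SPSU$ PIT]\label{thm:one}
Over any field, $\SV_{2k+1}$ hits every nonzero polynomial computed by a $\SPSU$ circuit. Hence these circuits have a deterministic blackbox PIT algorithm, and therefore also a whitebox one, running in time $s^{O(k)}$.
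\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item This one statement contains both Theorem~1.1 and Theorem~1.2(a) of \cite{DDS21}.
\item It answers the first question in \cite[Section~5]{DDS21}, which asks for the exponent $O(k)$ in the whitebox setting.
\end{enumerate}
\end{remark}

For factors of low degree we prove two bounds, one suited to constant parameters and one to growing parameters.

\begin{theorem}[$\SPSP{k}{\delta}$ PIT]\label{thm:two}
Let $f\neq0$ be computed by a $\SPSP{k}{\delta}$ circuit.
\begin{enumerate}
\item[(a)] Over any field, $\SV_m$ hits $f$ for $m=\delta^{k+1}+k$. This gives blackbox PIT in time $s^{O(\delta^{k+1}+k)}$.
\item[(b)] In characteristic $0$ or greater than $d^k$, $\SV_m$ hits $f$ for $m=385\,\delta\lceil k\log_2d\rceil$. This gives blackbox PIT in time $s^{O(\delta k\log s)}$.
\end{enumerate}
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
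\item Part (b) contains Theorem~1.2(b) of \cite{DDS21} for all $k$ and $\delta$, under the same assumption on the field. It saves a factor of $\delta$ in the exponent.
\item Part (a) is not needed to recover \cite{DDS21}, but it takes only a few extra lines. It answers the third question in \cite[Section~5]{DDS21}: the running time is polynomial for constant $k$ and $\delta$.
\end{enumerate}
\end{remark}

\subsection{Prior works on these models}

For linear factors and constant $k$, polynomial-time PIT is due to Kayal and Saxena \cite{KS07} in the whitebox setting, and to Saxena and Seshadhri \cite{SS12} in the blackbox setting over all fields. Saha, Saptharishi and Saxena \cite{SSS13} handled sums of univariates for $k=2$ by factoring. The work closest to ours is \cite{DDS21}, and we know of no later simplification of its proofs.

For $\SPSP{k}{\delta}$, polynomial time has been reached in several special cases. Sylvester--Gallai theorems give it in characteristic zero for $(k,\delta)=(3,2)$ \cite{PS21}, for $k=3$ and constant $\delta$ \cite{GOS25}, and for $\delta=2$ and constant $k$ \cite{GOSSS26}. Guo and Wang \cite{GW25} treated $k=3$ in every characteristic by normalizing curves, under a squarefreeness assumption that was removed in \cite{Guo26}. See \cite[Section~1.2]{KST26} for a recent account. To our knowledge the case $k\ge4$, $\delta\ge3$ was open.

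\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
Model & Time & Ref.\\\hline
$\Sigma^{[k]}\Pi\Sigma$ & $\poly(n,d^k)$ & \cite{SS12}\\
$\SPSP{3}{\delta}$, constant $\delta$ & $\poly(s)$ & \cite{GOS25,GW25,Guo26}\\
$\SPSP{k}{2}$, constant $k$ & $\poly(s)$ & \cite{GOSSS26}\\
Whitebox $\SPSU$ & $s^{O(k7^k)}$ & \cite{DDS21}\\
$\SPSU$ & $s^{O(k\log\log s)}$ & \cite{DDS21}\\
$\SPSP{k}{\delta}$ & $s^{O(\delta^2k\log s)}$ & \cite{DDS21}\\\hline
$\SPSU$ & $s^{O(k)}$ & Theorem~\ref{thm:one}\\
$\SPSP{k}{\delta}$, constant $k,\delta$ & $\poly(s)$ & Theorem~\ref{thm:two}(a)\\
$\SPSP{k}{\delta}$ & $s^{O(\delta k\log s)}$ & Theorem~\ref{thm:two}(b)
\end{tabular}
\caption{Deterministic tests, blackbox unless stated otherwise.}
\end{table}

\noindent\textbf{What makes the earlier proofs long.} The whitebox algorithm of \cite{DDS21} removes one summand at a time, by dividing and differentiating. This leaves the original model, so the proof introduces a larger class of rational circuits and carries five invariants through an induction. It also needs closure properties for sums of powers, a size recurrence, and PIT for read-once oblivious branching programs. The blackbox algorithms use a separate reduction, through the Jacobian, to known hitting sets for sums of powers. Our proof of Theorem~\ref{thm:one} never rewrites the circuit, and needs none of these ingredients.

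\subsection{Techniques and motivation}

We start from the principle of \emph{faithful} maps \cite{BMS13,ASSS16}. Let $T_1,\dots,T_r$ be a transcendence basis of the summands. To keep $f$ nonzero, it is enough to keep these $r\le k$ polynomials algebraically independent. We leave $r$ variables $\z$ free, and look for constants $\ba$ to substitute for the other variables $\bu$.

\subsubsection{A Newton polygon that cannot move}
Any $r+1$ of the factors $g_{ij}$ are algebraically dependent over $\F(\bu)$. Lemma~\ref{lem:key} says that $\ba$ is a good substitution as soon as no coefficient of these relations vanishes at $\ba$. Thus a question about long products becomes a question about $r+1$ factors at a time, where it is easy.

To prove the lemma, we certify the independence of the $T_i$ by a valuation that gives them $\Q$-linearly independent values. We then raise the value of $\bu-\ba$ from $0$ towards infinity. The values of the $T_i$ move continuously, but the relations confine them to a finite set. So they do not move, and the certificate survives the substitution.

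Detecting transcendence degree by valuations, and studying them through projections to $r+1$ coordinates, are classical in tropical geometry and go back to Bieri and Groves \cite{BG84}. Local constancy of tropical varieties in families is studied in \cite{HR22}. Our choice of $r$ distinguished factors resembles the certifying paths of \cite{KS07,SS12}. We have not seen Lemma~\ref{lem:key} itself in the literature.

\subsubsection{Counting derivatives of the Jacobian}
Theorem~\ref{thm:two}(b) shortens the route of \cite{DDS21} and uses the same ideas. We take the expansion of the Jacobian from \cite{ASSS16,DDS21}, and the trailing-monomial count of shifted partial derivatives \cite{Kay12} from Forbes \cite{For15}. Applying the count directly to the expansion removes the truncated power series, the conversion to sums of powers, and the construction of a faithful map.

\section{Preliminaries}

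\subsection{Notations and Definitions}

\begin{itemize}
\item \textbf{Circuits.} We write $\x=(x_1,\dots,x_n)$. As in \cite{DDS21}, size accounts for degree, so $n,d\le s$. We assume $d\ge2$ and discard zero summands. Each $T_i$ is then a nonzero scalar times at most $d$ nonconstant factors.

\item \textbf{Field.} Whether $f\circ\SV_m$ is zero does not change under field extension. So in the proofs we take $\F$ algebraically closed. The algorithm itself only needs $nd+1$ field elements. If $\F$ has fewer, it works in a small extension, as is usual for blackbox PIT.

\item \textbf{Valuation.} A valuation on a field $E$ is a map $\nu:E\to\R\cup\{\infty\}$, infinite exactly at $0$, with $\nu(gh)=\nu(g)+\nu(h)$ and $\nu(g+h)\ge\min\{\nu(g),\nu(h)\}$. If nonzero terms have pairwise distinct values, then the value of their sum is the least of these values. In particular, in a vanishing sum of nonzero terms, two terms have the same value.

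\item \textbf{Monomial valuation.} Let $t_1,\dots,t_n$ be algebraically independent over $\F$, and give them real weights. Assigning to each polynomial in the $t_i$ the least weight of its monomials defines a valuation on $\F(t_1,\dots,t_n)$. It is zero on $\F\setminus\{0\}$.
\end{itemize}

\subsection{Basic tools}\label{sec:basics}

\subsubsection*{The generator}
Fix distinct $\beta_1,\dots,\beta_n\in\F$. Let $\ell_1,\dots,\ell_n$ be the Lagrange polynomials, of degree $n-1$, with $\ell_i(\beta_i)=1$ and $\ell_i(\beta_j)=0$ for $j\ne i$. Following \cite{SV15}, put
\[
 \SV_m(\theta_1,\tau_1,\dots,\theta_m,\tau_m)\;:=\;\sum_{j=1}^m\tau_j\cdot\bigl(\ell_1(\theta_j),\dots,\ell_n(\theta_j)\bigr),
\]
and let $X_m\subseteq\F^n$ be its image. It hits $h$ exactly when $h$ is nonzero somewhere on $X_m$. We use three properties.
\begin{itemize}
\item[(G1)] $X_m+X_{m'}=X_{m+m'}$, and $X_m$ contains every vector with at most $m$ nonzero entries. For the latter, choose the $\theta_j$ among the $\beta_i$.
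\item[(G2)] $\SV_m$ hits every polynomial that has a monomial involving at most $m$ variables. Indeed, such a polynomial stays nonzero when the other variables are set to $0$.
\item[(G3)] If $\SV_m$ hits each of finitely many polynomials, then it hits their product. So they are all nonzero at a common point of $X_m$.
\end{itemize}

\subsubsection*{Algebraic independence}
The following is the principle of \cite{BMS13,ASSS16} in the form that we need.

\begin{lemma}[Faithful substitutions]\label{lem:faithful}
Let $f=T_1+\dots+T_k\ne0$, and let $T_1,\dots,T_r$ be a transcendence basis of the summands. If substituting constants for some variables keeps $T_1,\dots,T_r$ algebraically independent, then it keeps $f$ nonzero.
\end{lemma}
\begin{proof}
The minimal polynomial of $f$ over $\F(T_1,\dots,T_r)$ has a nonzero constant term. After clearing denominators, it shows that $f$ divides $A(T_1,\dots,T_r)$ in $\F[\x]$, for some nonzero polynomial $A$ over $\F$. The substitution keeps $A(T_1,\dots,T_r)$ nonzero.
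\end{proof}

\subsubsection*{Newton polygons}

\begin{fact}[{\cite[Chapter II, (6.3) and (8.1)]{Neu99}}]\label{fact:newton}
Let $L/E$ be a finite field extension and $\nu$ a nontrivial valuation on $E$. Then $\nu$ extends to $L$. Let $0\ne h\in L$ have minimal polynomial $\sum_{j=0}^Db_jW^j$ over $E$. Let $\sigma_j$ be the slope, over $[j-1,j]$, of the lower convex hull of the points $(i,\nu(b_i))$ with $b_i\ne0$. Then
\[
 \{\,w(h) : w\text{ extends }\nu\text{ to }L\,\}\;=\;\{-\sigma_1,\dots,-\sigma_D\}.
\]
\end{fact}

This combines two textbook statements. Under a fixed extension of $\nu$ to the algebraic closure $\overline E$, the conjugates of $h$ have the values $-\sigma_j$. The extensions of $\nu$ to $L$ are its pullbacks along the $E$-embeddings $L\to\overline E$.

\section{PIT for \texorpdfstring{$\SPSU$}{sums of products of sums of univariates}}\label{sec:one}

Split the variables as $\x=(\z,\bu)$, with $\z=(z_1,\dots,z_r)$ and $\bu=(u_1,\dots,u_{n-r})$, where $r\ge1$.

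\begin{definition}
A \emph{relation} for $g_0,\dots,g_r\in\F[\z,\bu]$ is a nonzero polynomial $P$ in $W_0,\dots,W_r$, with coefficients in $\F[\bu]$, such that $P(g_0,\dots,g_r)=0$. It is \emph{stable at} $\ba\in\F^{n-r}$ if none of its nonzero coefficients vanishes at $\ba$.
\end{definition}

For example, $z-u_1$ and $z-u_2$ have the relation $W_0-W_1+(u_1-u_2)$. It is stable at $\ba$ exactly when the two factors remain distinct at $\bu=\ba$.

\begin{lemma}[From factors to products]\label{lem:key}
Let $G\subset\F[\z,\bu]$ be a finite set of nonzero polynomials containing $z_1,\dots,z_r$. Suppose that every tuple in $G^{r+1}$ has a relation that is stable at $\ba$. Let $T_1,\dots,T_r$ be scalar multiples of products of elements of $G$, and suppose that they are algebraically independent over $\F(\bu)$. Then $T_1(\z,\ba),\dots,T_r(\z,\ba)$ are algebraically independent over $\F$.
\end{lemma}

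\begin{proof}
Take the monomial valuation on $\F(\bu,T_1,\dots,T_r)$ that gives the $u_j$ weight $0$ and the $T_i$ weights that are linearly independent over $\Q$. The field $\F(\x)$ is a finite extension of this field. Extend the valuation to it, and call the result $v$.

Each $v(T_i)$ is a sum of values of elements of $G$. Hence there are $y_1,\dots,y_r\in G$ whose values are linearly independent over $\Q$. Distinct monomials in $\y=(y_1,\dots,y_r)$ have distinct values, and nonzero elements of $\F(\bu)$ have value $0$. So $\y$ is algebraically independent over $\F(\bu)$, and $\F(\x)$ is a finite extension of $E:=\F(\bu,\y)$.

For real $\lambda\ge0$, let $\nu_\lambda$ be the monomial valuation on $E$, in the generators $u_j-a_j$ and $y_i$, with weights
\[
 \nu_\lambda(u_j-a_j)=\lambda,\qquad \nu_\lambda(y_i)=v(y_i).
\]
By the previous paragraph, $v$ extends $\nu_0$. For fixed nonzero $b\in E$, the value $\nu_\lambda(b)$ is continuous in $\lambda$, being a difference of two minima of finitely many affine functions. Call a valuation on $\F(\x)$ \emph{admissible} if it extends some $\nu_\lambda$.

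\medskip\noindent\textbf{Step 1: Each $g\in G$ takes finitely many admissible values.}
Write a stable relation for $(g,y_1,\dots,y_r)$ as
\[
 \sum_{\e}c_\e(\bu)\,g^{e_0}y_1^{e_1}\cdots y_r^{e_r}\;=\;0,\qquad\text{with all }c_\e(\ba)\ne0 .
\]
Let $w$ be admissible. The expansion of $c_\e$ in $\bu-\ba$ has a nonzero constant term, so $w(c_\e)=0$. Two terms of the sum, indexed by $\e\ne\e'$, have the same value. That is,
\[
 (e_0-e_0')\,w(g)\;=\;\sum_{i=1}^r(e_i'-e_i)\,v(y_i).
\]
The $v(y_i)$ are linearly independent over $\Q$, so $e_0\ne e_0'$. Thus $w(g)$ is determined by the pair $(\e,\e')$, and there are finitely many pairs.

\medskip\noindent\textbf{Step 2: Every $\nu_\lambda$ has an extension $w$ with $w(T_i)=v(T_i)$ for all $i$.}
By Step~1, the vectors $(w(T_1),\dots,w(T_r))$, over all admissible $w$, form a finite set $S\subset\R^r$. Choose $\e\in\N^r$ such that the inner product with $\e$ is injective on $S$; this only requires avoiding finitely many hyperplanes. Put $h:=T_1^{e_1}\cdots T_r^{e_r}$. For admissible $w$, the number $w(h)$ lies in a fixed finite set and determines all the $w(T_i)$.

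Let $\sigma_1(\lambda),\dots,\sigma_D(\lambda)$ be the slopes in Fact~\ref{fact:newton} for $h$ and $\nu_\lambda$. The coefficients $b_i$ of the minimal polynomial do not depend on $\lambda$. The height of the lower hull at an integer is the minimum of finitely many fixed convex combinations of the $\nu_\lambda(b_i)$. Hence each $\sigma_j$ is continuous on $[0,\infty)$. By Fact~\ref{fact:newton}, $-\sigma_j(\lambda)$ is always an admissible value of $h$. A continuous function on an interval with finitely many values is constant, so each $\sigma_j$ is constant.

Since $v$ extends $\nu_0$, we have $v(h)=-\sigma_j(0)=-\sigma_j(\lambda)$ for some $j$. By Fact~\ref{fact:newton} again, $\nu_\lambda$ has an extension $w$ with $w(h)=v(h)$. This $w$ is as required.

\medskip\noindent\textbf{Step 3: Let $\lambda$ grow.}
Suppose that $F:=A(T_1,\dots,T_r)$ satisfies $F(\z,\ba)=0$, for some nonzero polynomial $A$ over $\F$. For each $\lambda$, take $w$ from Step~2. The monomials in the $T_i$ have pairwise distinct values, which are the same under $w$ and $v$. So $w(F)=v(F)$, a real number that does not depend on $\lambda$.

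On the other hand, expand $F$ in $\z$ and $\bu-\ba$. Every monomial contains some $u_j-a_j$, and the values $w(z_i)$ are bounded by Step~1. Hence $w(F)\ge\lambda-C$, with $C$ independent of $\lambda$. For large $\lambda$ this is a contradiction.
\end{proof}

\begin{corollary}\label{cor:hit}
Let $f\ne0$ be as in \eqref{eq:model}, and let $G$ consist of its nonconstant factors $g_{ij}$ and the variables. Suppose that, for every split $\x=(\z,\bu)$ with $1\le r\le k$, every tuple in $G^{r+1}$ has a relation whose nonzero coefficients are all hit by $\SV_m$. Then $\SV_{m+k}$ hits $f$.
\end{corollary}

\begin{proof}
Reorder the summands so that $T_1,\dots,T_r$ is a transcendence basis. If $r=0$, then $f$ is a nonzero constant. Otherwise, complete $T_1,\dots,T_r$ to a transcendence basis of $\F(\x)$ with $n-r$ variables $\bu$, and call the remaining variables $\z$.

Fix one relation as in the hypothesis for each tuple. By (G3), some $\bb\in X_m$ is a non-root of all their nonzero coefficients. So the relations are stable at the $\bu$-part $\ba$ of $\bb$. Lemmas~\ref{lem:key} and~\ref{lem:faithful} give $f(\z,\ba)\ne0$. Thus $f$ is nonzero at a point that differs from $\bb$ in at most $k$ coordinates. By (G1), this point lies in $X_{m+k}$.
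\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
We verify the hypothesis of Corollary~\ref{cor:hit} with $m=k+1$. Let $g_0,\dots,g_r$ be sums of univariates, and write $g_i=p_i(\z)+q_i(\bu)$ with $q_i(\boldsymbol 0)=0$. The $p_i$ are $r+1$ polynomials in $r$ variables, so $Q(p_0,\dots,p_r)=0$ for some nonzero $Q$ over $\F$. Then
\[
 P\;:=\;Q\bigl(W_0-q_0(\bu),\dots,W_r-q_r(\bu)\bigr)
\]
is a relation for $g_0,\dots,g_r$. Its coefficients are polynomials in $\q=(q_0,\dots,q_r)$.

Write $\q(\bu)=\sum_j\q_j(u_j)$, where $\q_j:\F\to\F^{r+1}$ and $\q_j(0)=\boldsymbol 0$. For a set $I$ of indices, let $Y_I$ be the Zariski closure of $\sum_{j\in I}\q_j(\F)$. This is an irreducible subvariety of $\F^{r+1}$. Start from $I=\emptyset$, and add one index at a time for as long as some index enlarges $Y_I$. Each addition raises the dimension, so we stop with $|I|\le r+1$.

At that point $Y_I+\q_j(\F)\subseteq Y_I$ for every $j\notin I$. Adding these curves one after another shows that $Y_I$ contains the whole image of $\q$. So a polynomial in $\q$ that vanishes at every $\bu$ supported on $I$ vanishes identically. By (G1), $\SV_{k+1}$ therefore hits every nonzero coefficient of $P$, and $\SV_{2k+1}$ hits $f$. The running time is checked below.
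\end{proof}

\subsection{Algorithm}

Algorithm~\ref{alg} is the test for both theorems. The valuations and relations occur only in its analysis.

\begin{algorithm}[ht]
\caption{Blackbox PIT, with $m$ as in Theorem~\ref{thm:one} or Theorem~\ref{thm:two}}\label{alg}
\begin{algorithmic}[1]
\STATE Fix a set $B\subseteq\F$ of $nd+1$ elements.
\STATE Evaluate $f$ at every point of $\SV_m(B^{2m})$.
\STATE Output ``zero'' if all the values are $0$, and ``nonzero'' otherwise.
\end{algorithmic}
\end{algorithm}

The polynomial $f\circ\SV_m$ has $2m$ variables and degree at most $nd$. If it is nonzero, then it is nonzero somewhere on $B^{2m}$. There are $(nd+1)^{2m}=s^{O(m)}$ evaluations. Over $\Q$, take $\beta_i=i$ and $B=\{0,\dots,nd\}$. The points then have bit length $\poly(s,m)$, so evaluating a given circuit at all of them takes $s^{O(m)}$ bit operations.

\section{PIT for \texorpdfstring{$\SPSP{k}{\delta}$}{bounded bottom fanin}}

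We use one classical fact for each part of Theorem~\ref{thm:two}.

\begin{fact}[Perron; see {\cite[Theorem 1.1]{Plo05}}]\label{fact:perron}
Over any field, $n+1$ polynomials in $n$ variables, of degrees $d_1,\dots,d_{n+1}\ge1$, are annihilated by a nonzero polynomial of degree at most $d_1\cdots d_{n+1}$.
\end{fact}

\begin{fact}[Jacobian criterion; see \cite{BMS13}]\label{fact:jacobian}
Let $T_1,\dots,T_r$ have degree at most $d$, and let the characteristic be $0$ or greater than $d^r$. Then $T_1,\dots,T_r$ are algebraically independent if and only if the matrix $(\partial_{x_j}T_i)$ has rank $r$ over $\F(\x)$.
\end{fact}

\subsection{Constant \texorpdfstring{$k$ and $\delta$}{k and delta}}

\begin{proof}[Proof of Theorem~\ref{thm:two}(a)]
Let $g_0,\dots,g_r$ be nonconstant of degree at most $\delta$, with $r\le k$. Apply Fact~\ref{fact:perron} to the $n+1$ polynomials $u_1,\dots,u_{n-r},g_0,\dots,g_r$. The result is a relation for $g_0,\dots,g_r$ whose coefficients have degree at most $\delta^{k+1}$. By (G2), $\SV_{\delta^{k+1}}$ hits the nonzero ones. Now apply Corollary~\ref{cor:hit}.
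\end{proof}

\subsection{Growing \texorpdfstring{$k$ and $\delta$}{k and delta}}

In this subsection the characteristic is $0$ or greater than $d^k$. Put $t:=\lceil k\log_2d\rceil$, so that $k\le t$ and $d^k\le2^t$.

\begin{lemma}[Small support]\label{lem:support}
Let $f=T_1+\dots+T_k\ne0$ be a $\SPSP{k}{\delta}$ circuit with $T_i(\boldsymbol 0)\ne0$ for all $i$. Then $f$ has a monomial involving at most $384\,\delta t$ variables.
\end{lemma}

\begin{proof}
Choose a monomial of $f$ with the fewest variables, and set all other variables to $0$. The hypotheses persist, and each remaining variable divides $f$. Let $n$ now be the number of remaining variables. We must bound $n$, and may assume $n\ge2t$.

\medskip\noindent\textbf{The Jacobian.}
Let $T_1,\dots,T_r$ be a transcendence basis of the summands, so $1\le r\le t$. By Fact~\ref{fact:jacobian}, there is a split $\x=(\z,\bu)$ with $J:=\det(\partial_{z_j}T_i)\ne0$. Setting any one variable of $\bu$ to $0$ kills $f$. By Lemma~\ref{lem:faithful} it makes $T_1,\dots,T_r$ dependent, and so it kills $J$. Thus every variable of $\bu$ divides $J$.

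The product rule and the multilinearity of the determinant give
\begin{equation}\label{eq:R}
 R\;:=\;\frac{J}{T_1\cdots T_r}\;=\;\sum_{g_1,\dots,g_r}\frac{\det(\partial_{z_j}g_i)}{g_1\cdots g_r},
\end{equation}
where $g_i$ runs over the nonconstant factors of $T_i$, with multiplicity. There are at most $d^r\le2^t$ terms.

Let $N(c,b):=\binom{c+b}{c}$ be the number of monomials of degree at most $b$ in $c$ variables. Consider all the functions $M\cdot\partial_SR$ of the following form. Here $S$ is a set of $t$ variables from $\bu$, the operator $\partial_S$ differentiates once in each of them, and $M$ is a monomial of degree at most $\delta n$ in the variables outside $S$. There are $\binom{n-r}{t}N(n-t,\delta n)$ choices of $(S,M)$.

\medskip\noindent\textbf{These functions are linearly independent.}
Since $T_i(\boldsymbol 0)\ne0$, the function $R$ is a power series. Its least monomial $\mu$ in the graded lexicographic order is that of $J$. The exponent in $\mu$ of each variable of $\bu$ lies between $1$ and $r(d-1)<d^k$, so it is nonzero in $\F$. Hence the least monomial of $M\cdot\partial_SR$ is $\mu M/\prod_{x\in S}x$. This monomial determines $S$, as the set of variables whose exponent is smaller than in $\mu$, and then it determines $M$. Power series with distinct least monomials are linearly independent.

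\medskip\noindent\textbf{They lie in a small space.}
Differentiating a term of \eqref{eq:R} $t$ times gives a sum of fractions
\[
 \frac{p}{g_1^{1+e_1}\cdots g_r^{1+e_r}},\qquad e_i\ge0,\quad \sum_i e_i\le t,\quad \deg p\le(r+t)\delta\le2t\delta .
\]
There are $\binom{r+t}{r}\le4^t$ choices of $\e$. Multiplying by $M$ adds at most $\delta n$ to $\deg p$. Comparing dimensions,
\begin{equation}\label{eq:count}
 \binom{n-r}{t}\,N(n-t,\delta n)\;\le\;8^t\,N(n,\delta n+2t\delta).
\end{equation}
For $b\ge\delta n$ and $c\ge n-t\ge n/2$, we have
\[
 \frac{N(n,b+1)}{N(n,b)}=1+\frac{n}{b+1}\le1+\frac1\delta,\qquad
 \frac{N(c+1,\delta n)}{N(c,\delta n)}=1+\frac{\delta n}{c+1}\le3\delta .
\]
Use the first bound $2t\delta$ times and the second $t$ times. Since $(1+1/\delta)^{2\delta}<8$, we get $N(n,\delta n+2t\delta)\le(24\delta)^tN(n-t,\delta n)$. So \eqref{eq:count} yields
\[
 \Bigl(\frac{n}{2t}\Bigr)^t\;\le\;\binom{n-r}{t}\;\le\;(192\,\delta)^t,
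\]
and $n\le384\,\delta t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}(b)]
By (G2) and (G3), some $\bb\in X_\delta$ is a non-root of every factor $g_{ij}$. Lemma~\ref{lem:support} applies to $f(\x+\bb)$, so by (G2) this polynomial is nonzero somewhere on $X_{384\delta t}$. By (G1), $f$ is nonzero somewhere on $X_{384\delta t+\delta}\subseteq X_{385\delta t}$.
\end{proof}

\begin{remark}
We used the top sum only in Lemma~\ref{lem:faithful}, and there only to know that $f$ is algebraic over $\F(T_1,\dots,T_r)$. So the same generators hit every nonzero polynomial $C(T_1,\dots,T_\ell)$, for any number of products $T_i$ of transcendence degree at most $k$. This is the more general setting of \cite[Section~4]{DDS21}. One only has to take $|B|>n\deg f$ in Algorithm~\ref{alg}.
\end{remark}

\section{Conclusion}

All three tests of \cite{DDS21} can be replaced by evaluation on one generator, and for constant parameters this test runs in polynomial time on both models. Several questions remain.
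\begin{enumerate}
\item Does $\SV_m$ hit $\SPSP{k}{\delta}$ circuits with $m=\poly(k,\delta)$?
\item Are there useful relations when the factors are sums of bivariates, or arbitrary sparse polynomials? Lemma~\ref{lem:key} places no restriction on the factors.
\item Our proof avoids rank bounds for identities. Can valuations also establish the bounds conjectured in \cite{BMS13}?
\end{enumerate}

\end{document}
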